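# Nonlinear stability and instability of static solutions of the spherically symmetric Einstein–Vlasov system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider static solutions of the asymptotically flat, spherically symmetric Einstein–Vlasov system, with either a regular centre or a central black hole. We prove that positivity of the constrained second variation of the mass implies nonlinear stability for all time. With a regular centre, the perturbed spacetimes are global and causally geodesically complete. We also prove that a growing mode implies nonlinear instability. The steady state need not be small. Consequently, isotropic clusters are nonlinearly stable up to the first critical point of the mass, and polytropes up to the first critical point of the binding energy. Small Vlasov shells around a Schwarzschild black hole are nonlinearly stable, and highly relativistic clusters are nonlinearly unstable. The main new tool is a bound on particle momenta that is uniform in time.

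## 1. Introduction

### 1.1 Previous results

Minkowski space is nonlinearly stable for the Einstein–Vlasov system [RR, FJS, LT]. For non-vacuum steady states, the known stability theorems are linear.

* Hadžić and Rein [HR] proved linear stability of isotropic steady states with small central redshift.
* Hadžić, Lin and Rein [HLR] proved that a growing mode exists at large redshift. They list nonlinear stability at small redshift and nonlinear instability at large redshift as open problems. Their comparison with fluid stars, combined with [HL], gives spectral stability up to the first maximum of the mass.
* Günther, Rein and Straub [GRS] characterized linear stability by a Birman–Schwinger principle. They deduced linear stability of small shells around a black hole.
* Ipser [I] argued for linear stability up to the first maximum of the binding energy. This *weak binding energy hypothesis* is supported numerically, but his argument is not rigorous; see [GSR].

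On the nonlinear side, Andréasson and Kunze [AK] constructed minimizers of a particle number–Casimir functional. Eo [E] proved nonlinear phase mixing for small matter near Schwarzschild on a long finite time scale. To our knowledge, no non-vacuum steady state was known to be nonlinearly stable, or to be nonlinearly unstable.

The Newtonian theory [GR, GL, LMR] does not carry over directly, because the Einstein–Vlasov system is energy supercritical. Its conserved quantities do not prevent a little matter from concentrating at the centre; see the review [R].

### 1.2 Setting

The metric is $-e^{2\mu}dt^2+e^{2\lambda}dr^2+r^2d\omega^2$. Put
$$r=|x|,\quad w=x\cdot v/r,\quad L=|x\times v|^2,\quad \gamma=\sqrt{1+|v|^2},\quad N=e^{\mu-\lambda},\quad \chi=e^{\mu+\lambda}.$$
The spherically symmetric density $f(t,x,v)\ge0$ is constant along the geodesics
$$\dot r=\frac{Nw}{\gamma},\qquad \dot w=-w\,\partial_t\lambda-N\mu'\gamma+\frac{NL}{r^3\gamma},\qquad \dot L=0. \tag{1}$$
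With $(\rho,p,j,p_T)=\int(\gamma,\ w^2/\gamma,\ w,\ L/(2r^2\gamma))f\,dv$, the field equations are
$$m=M+\int_{2M}^r4\pi s^2\rho\,ds,\quad e^{-2\lambda}=1-\frac{2m}r,\quad \mu'=e^{2\lambda}\Big(\frac m{r^2}+4\pi rp\Big),\quad \partial_t\lambda=-4\pi r\chi j, \tag{2}$$
with $\mu(t,\infty)=0$. The case $M=0$ is a regular centre. The case $M>0$ is a black hole of mass $M$, and then $r>2M$.

We use the following Cauchy theory for compactly supported $C^1$ data with $2m<r$.

* If $M=0$, there is a unique local classical solution. It continues as long as $|v|$ stays bounded on its support [RR].
* If $M>0$, the solution exists for all $t\ge0$ [GRS, §1.1]. This rests on the theorem of [RRS] that there is no breakdown while the matter stays away from the centre.

**Steady states.** We consider static solutions $(f_0,\lambda_0,\mu_0)$, with $f_0\not\equiv0$, of the form
$$f_0=\varphi(E,L)\mathbf 1_{r>r_0},\qquad \varphi(E,L)=\phi(E)(L-L_0)_+^l,\qquad E=e^{\mu_0}\gamma .$$
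Here $l,L_0\ge0$, and $l=L_0=0$ is the isotropic case. For some $E_0\in(0,1)$, the function $\phi\in C(0,\infty)$ vanishes on $[E_0,\infty)$ and is $C^1$ with $\phi'<0$ on $(0,E_0)$. The metric coefficients are $C^2$ for $r>2M$. Let $\Psi_L=e^{\mu_0}\sqrt{1+L/r^2}$.

If $M=0$, then $r_0=0$. If $M>0$, we require
$$L_0>12M^2,\qquad r_0=s_{L_0},\qquad \Psi_{L_0}(r_0)>E_0,\qquad\text{where } s_L=\frac{6M}{1+\sqrt{1-12M^2/L}}.$$
The radius $s_L$ is the top of the Schwarzschild potential barrier. These three conditions hold for the shells of [GRS, §2.2], whatever their size.

**The linear conditions.** Let $\Omega_0=\{f_0>0\}$. Let $\varphi'=\partial_E\varphi$ on $\Omega_0$ and $\varphi'=0$ elsewhere. Let $H$ be the Hilbert space of spherically symmetric functions on $\Omega_0$ with $\|h\|^2=\iint e^{\lambda_0}h^2/|\varphi'|\,dx\,dv$. Put
$$m_h(r)=\int_{|x|<r}\int\gamma h\,dv\,dx,\qquad \lambda_h=e^{2\lambda_0}m_h/r.$$
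The second variation of the energy–Casimir functional is
$$\mathcal A(h)=\|h\|^2-\int e^{\mu_0-\lambda_0}(2r\mu_0'+1)\lambda_h^2\,dr .$$
Let $\mathcal T$ be the skew-adjoint generator of transport by the static flow on $H$. For $\xi\in D(\mathcal T)$ odd in $w$, put
$$\mathcal B\xi=\mathcal T\xi+4\pi r|\varphi'|e^{2\mu_0+\lambda_0}\frac{w^2}\gamma j_\xi,\qquad j_\xi=\int w\xi\,dv.$$
The form $\mathcal A(\mathcal B\xi)$ is closed and semibounded, because it differs from $\|\mathcal B\xi\|^2$ by a bounded form and $\mathcal B-\mathcal T$ is bounded. Its self-adjoint operator is the Antonov operator $\mathcal L$ of [HLR, GRS]. Our two hypotheses are the following.

**(S)** $\mathcal A(h)>0$ for every nonzero $h\in H$ that preserves the Casimirs to first order, meaning
$$\iint e^{\lambda_0}q(E,L)\,(h-\lambda_h\,w\,\partial_wf_0)\,dx\,dv=0\quad\text{for all bounded Lipschitz }q. \tag{3}$$

**(U)** $\mathcal L$ has a negative eigenvalue, that is, there is a growing mode.

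### 1.3 Results

Fix any compact neighbourhood $\mathcal U$ of $\operatorname{supp}f_0$, contained in $\{r>2M\}$ if $M>0$. Fix any $B>\sup f_0$. Let $\mathcal D$ be the set of spherically symmetric $\mathring f\in C^1$ with $0\le \mathring f\le B$ and support in $\mathcal U$. If $M=0$, put $r_*=0$. If $M>0$, fix any $r_*\in(2M,3M]$ with $r_*<\min_{\mathcal U}r$.

**Theorem 1 (stability).** *Assume (S). There are $\delta_0,C>0$ such that, if $\mathring f\in\mathcal D$ and $\delta=\|\mathring f-f_0\|_{L^1}\le\delta_0$, the solution exists for all $t\ge0$. In the region $r>r_*$ it satisfies*
$$\|f(t)-f_0\|_{L^1}+\|\lambda(t)-\lambda_0\|_{\infty}+\|\mu(t)-\mu_0\|_\infty\le C\sqrt\delta,\qquad |v|\le C\ \text{ on }\operatorname{supp}f(t).$$
*If $M=0$, the same holds for $t\le0$, and the spacetime is timelike and null geodesically complete. If $M>0$, the accreted mass $m(t,r_*)-M$ is at most $C\delta$.*

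The perturbations need not preserve the mass or the Casimirs. They may contain particles that escape or fall into the black hole.

**Theorem 2 (instability).** *Assume (U). There are $\varepsilon_0,C>0$ and, for all small $s>0$, data $\mathring f^s\in\mathcal D$ with $\|\mathring f^s-f_0\|_{L^1}\le Cs$ and the following property. The solution exists up to a time $t_s\le C|\ln s|$ at which $\|f(t_s)-f_0\|_{L^1(r>r_*)}\ge\varepsilon_0$. If $f_0\in C^1$, then $\mathring f^s\to f_0$ in $C^1$.*

In particular, the large-redshift clusters of this class for which [HLR] produces a growing mode are nonlinearly unstable.

For the last theorem, let $\Phi$ vanish on $(-\infty,0]$ and be $C^1$ with $\Phi'>0$ on $(0,1)$. Assume $\Phi(\alpha)\sim c\alpha^k$ as $\alpha\downarrow0$, with $c>0$ and $0<k<3/2$. Examples are the polytropes $\alpha_+^k$ and the King model $(e^\alpha-1)_+$.

For each $\kappa>0$ there is a compactly supported steady state $f_\kappa=\Phi(1-E/E_0)$ with regular centre and redshift parameter $\kappa=\ln E_0-\mu_0(0)$ [RaR]. Let $\mathsf M(\kappa)$ be its ADM mass and $\mathsf N(\kappa)=\iint e^{\lambda_0}f_\kappa$ its particle number. Let $\kappa_1$ be the infimum of the critical points of $\mathsf M$, and $\kappa_2$ that of the binding energy $1-\mathsf M/\mathsf N$, with $\inf\emptyset=\infty$.

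**Theorem 3 (where (S) holds).**

*(a) $\kappa_1>0$, and $f_\kappa$ satisfies (S) for all $0<\kappa<\kappa_1$.*

*(b) For polytropes, $\kappa_2>0$, and $f_\kappa$ satisfies (S) for all $0<\kappa<\kappa_2$.*

*(c) Let a steady state of §1.2 satisfy the hypotheses of [GRS, §4.1]: single-well structure, and radial periods bounded above and below. Then linear stability, $\inf\operatorname{spec}\mathcal L>0$, implies (S).*

Let $\mathcal M$ be the Hilbert–Schmidt operator of [GRS]. That paper proves that $\|\mathcal M\|<1$ is equivalent to linear stability and that $\|\mathcal M\|>1$ is equivalent to (U). So in case (c), **the steady state is nonlinearly stable if $\|\mathcal M\|<1$ and nonlinearly unstable if $\|\mathcal M\|>1$.** In particular, the small shells of [GRS, Theorem 1.2] with $l\ge0$ are nonlinearly stable.

We do not treat the marginal case $\|\mathcal M\|=1$, asymptotic stability, or non-spherical perturbations.

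### 1.4 Method

Suppose the momenta are bounded by $P$. Then the problem is no longer supercritical, and an energy–Casimir argument gives closeness in $L^1$. For this step we adapt the normalization argument of [GR] and the convex duality of [GL].

The new step, in §3, shows that closeness in $L^1$ improves the bound to $P/2$, uniformly in time. The force on a particle is not pointwise close to the static force. However, by conservation of radial momentum, the difference is a total derivative plus a small error. (A related use of Green's formula to avoid pointwise matter terms appears in [A].) A virial quantity then shows that a fast particle leaves before it can gain much energy.

Instability follows from the same momentum bound and a Chetaev function.

## 2. Canonical variables

Since $0\le\mu_0'\le Cr(1+r)^{-3}$ on $r>r_*$, we can define
$$\gamma_*(L)^2=2\sup_{r>r_*}\Big(1+r\mu_0'+\frac{L\mu_0'}r\Big),\qquad C_0=\exp\Big(\pi+2+\sup_{r>r_*}|\mu_0|\Big),$$
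$$L_1=\max_{\mathcal U}L,\qquad P=2C_0\max\{\max_{\mathcal U}\gamma,\ \gamma_*(L_1)\}.$$
Fix $\eta>0$ with $E_1:=E_0+\eta<1$ and, if $M>0$, with $E_0+4\eta\le\Psi_{L_0}(r_0)$. Define $R$ by $e^{\mu_0(R)}=E_1$.

Constants $C,c>0$ may depend on all these fixed quantities, including $P$. They never depend on time or on the small parameter $\varepsilon\le1$.

### 2.1 States

A *state* is a pair $(f,\sigma)$ with the following properties.

* $f$ is measurable and spherically symmetric on $\{r>r_*\}$, with $0\le f\le B$ and with bounded support in $\{\gamma\le P,\ L\le L_1\}$.
* $\sigma\ge0$, and $\sigma=0$ if $M=0$.
* $m=M+\sigma+\int_{r_*}^r4\pi s^2\rho\,ds$ satisfies $2m<r$, and the metric defined by (2) satisfies $|\lambda-\lambda_0|\le1$.

For a solution we take $f(t)|_{r>r_*}$ and $\sigma(t)=m(t,r_*)-M$.

Let $u=e^\lambda w$ and $F(r,u,L)=f(r,e^{-\lambda}u,L)$. We work on $Z=\{r>r_*,\ u\in\mathbb R,\ 0<L<L_1\}$, with measures
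$$d\nu=4\pi^2du\,dL,\qquad dz=dr\,d\nu=e^\lambda dx\,dv.$$
Static objects ($f_0$, $E$, $\varphi'$, $\Omega_0$, elements of $H$) are transferred to $Z$ by $u=e^{\lambda_0}w$. The function $f_0$ becomes $F_0$. A state is *$\varepsilon$-close* if $\|F-F_0\|_1+\sigma\le\varepsilon$.

With $a=1-2m/r$, define
$$K(m)=\sqrt{a(1+L/r^2)+a^2u^2}=e^{-\lambda}\gamma .$$
Its derivatives at fixed $(r,u,L)$ are
$$K_m=-\frac{e^\lambda}r\Big(\gamma+\frac{w^2}\gamma\Big),\qquad K_{mm}=-\frac{e^{3\lambda}(\gamma^2-w^2)^2}{r^2\gamma^3}. \tag{4}$$
Since $\lambda'+\mu'=4\pi re^{2\lambda}(\rho+p)$, the field equations give
$$m'=\int K(m)F\,d\nu,\qquad \ln\chi(r)=\int_r^\infty\!\!\int K_m(m)F\,d\nu\,dr'. \tag{5}$$
Equations (1) are Hamilton's equations in $(r,u)$ for $\mathcal E=e^\mu\gamma=\chi K(m)$. The flow therefore preserves $dz$. Note that $E=\chi_0K(m_0)$.

All states are supported in a set $\{u^2+L/r^2\le C\}\subset Z$, whose $\nu$-measure at radius $r$ is at most $C\min(r^2,1)$. On this set, $|\partial_m^iK|\le Cr^{-i}$ for $i\le3$ and arguments between $m_0$ and $m$. From now on, $K_m$ and $K_{mm}$ without argument are evaluated at $m_0$.

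### 2.2 A distance to the steady state

Put $\bar E=E$ for $r>r_0$, and $\bar E=\max(E,E_1)$ for $r\le r_0$. Then $F_0=\varphi(\bar E,L)$ on all of $Z$.

Let $E_*=\frac12\inf_ZE>0$. For $y<E_*$, redefine $\varphi(y,L)=\varphi(E_*,L)+E_*-y$. This does not change $F_0$. For each $s>0$, the equation $\varphi(y,L)=s$ now has a unique solution $y=\varphi^{-1}(s,L)\in[E_*-s,E_0)$. Define
$$D(z)=\int_{F_0(z)}^{F(z)}\big(\bar E-\varphi^{-1}(s,L)\big)ds,\qquad d=\int_Z D\,dz .$$
The integrand has the sign of $s-F_0$, so $0\le D\le C|F-F_0|$.

As a function of $F\ge0$, the quantity $\tau(F-F_0)-D$ is maximal at $F=\varphi(\bar E-\tau,L)$. Hence
$$\tau(F-F_0)\le D+D^*(\tau,z),\qquad D^*(\tau,z)=\int_0^\tau(\tau-s)\,|\partial_E\varphi(\bar E-s,L)|\,ds. \tag{6}$$

For $|\tau|\le\tau_0:=\min(\eta,E_*)$, the function $D^*$ vanishes unless $\bar E=E<E_1$, which forces $r\le R$. At fixed $x$ we have $dv=4\pi e^{-\mu_0}\gamma|v|\,dE\le C\,dE$ there. Also $\phi'\in L^1(E_*,\infty)$. Therefore $\sup_x\int|\varphi'|\,dv<\infty$ and
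$$\frac1{4\pi r^2}\int D^*(\tau,z)\,d\nu\le C\tau^2\mathbf 1_{r\le R}. \tag{7}$$
By continuity of translations of $\phi'$ in $L^1$, we also have
$$\lim_{s\to0}s^{-2}\int D^*(s\psi(z),z)\,dz=\frac12\int|\varphi'|\psi^2dz, \tag{8}$$
uniformly for $\psi$ in bounded subsets of $L^\infty(Z)$.

Put
$$n(r)=\frac1{4\pi r^2}\int|F-F_0|\,d\nu,\qquad \varrho=\|n\|_{L^1(dx)}+\|n\|_{L^2(dx)}+\sigma,\qquad \tilde n=n+\varrho\mathbf 1_{r\le R}.$$
Then $n\le C(1+r)^{-2}$ and $\|n\|_{L^1}=\|F-F_0\|_1$.

**Lemma 4.** *Every $\varepsilon$-close state satisfies:*

*(a) $|m-m_0|\le C\big(\sigma+\int_{|x|<r}n\,dx\big)\le C\varrho\min(r^{3/2},1)$.*

*(b) $|\lambda-\lambda_0|+|\mu-\mu_0|\le C\varrho/(1+r)$.*

*(c) Each of $\rho,p,j,p_T$ differs from its static value by at most $C\tilde n$.*

*(d) $\|n\|_{L^1}+\|n\|_{L^2}\le C\sqrt d$. In particular, $\varrho\le C(\sqrt d+\sigma)\le C\sqrt\varepsilon$.*

*(e) The quantities $\|F-F_0\|_1+\sigma$ and $\|f-f_0\|_{L^1(r>r_*)}+\sigma$ are comparable. This holds for every state.*

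*Proof.* (a) By (5), $|(m-m_0)'|\le Cr^2n+Cr|m-m_0|\mathbf 1_{r\le R}$. Apply Gronwall's lemma and Cauchy–Schwarz.

(b) We have $|\lambda-\lambda_0|\le C|m-m_0|/r$. By (5), $|\ln(\chi/\chi_0)|\le C\int_{|x|>r}\tilde n|x|^{-1}dx$. Now use $|x|^{-1}\in L^2_{\rm loc}(\mathbb R^3)$.

(c) Each source has the form $(4\pi r^2)^{-1}\int G(\lambda,u,L/r^2)F\,d\nu$ with $G$ smooth.

(d) By (6) and (7), for $0\le\tau\le\tau_0$,
$$\tau n\le(4\pi r^2)^{-1}\int D\,d\nu+C\tau^2\mathbf 1_{r\le R}.$$
Take $\tau=n(r)/C'$ with $C'$ large and integrate in $x$. This gives $\|n\|_{L^2}^2\le Cd$. Taking $\tau=\|n\|_{L^1}/C'$ instead gives $\|n\|_{L^1}^2\le Cd$.

(e) Let $\tilde F_0=f_0(r,e^{-\lambda}u,L)$. Then $\|F-\tilde F_0\|_1=\iint e^\lambda|f-f_0|$. Since $f_0$ is monotone in $|w|$,
$$\|\tilde F_0-F_0\|_1=\iint|e^\lambda-e^{\lambda_0}|f_0\le C\|m-m_0\|_\infty .$$
The right side is controlled by either of the two quantities. ∎

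### 2.3 The second variation

For $g\in H$, define the linearized mass function $\hat m_g$ by $(\chi_0\hat m_g)'=\int Eg\,d\nu$ and $\hat m_g(r_*)=0$. Put
$$\mathcal C(g)=\int\chi_0\big(2K_m\hat m_g\,g+K_{mm}\hat m_g^2F_0\big)dz,\qquad \mathcal Q(g)=\|g\|^2+\mathcal C(g).$$
We use the same letters for the associated symmetric bilinear forms.

By Cauchy–Schwarz, $|\hat m_g|\le C\|g\|\min(r^{3/2},1)$, and $\chi_0\hat m_g$ is $\frac12$-Hölder with constant $C\|g\|$. So $g\mapsto\hat m_g/r$ is compact from $H$ to $L^\infty$, and $\mathcal C$ is a compact form. It depends only on the part of $g$ that is even in $u$.

**Lemma 5.** *The map $h\mapsto g=h-\lambda_hw\partial_wf_0$ is a bijection of $H$, and $\mathcal A(h)=\mathcal Q(g)$. For odd $\xi\in D(\mathcal T)$, it sends $\mathcal B\xi$ to $\mathcal T\xi$.*

*Proof.* Let $\vartheta=e^{\mu_0}w^2/\gamma$, so that $-w\partial_wf_0=|\varphi'|\vartheta$. Integration by parts in $w$ gives $\int\gamma|\varphi'|\vartheta\,dv=\rho_0+p_0$. Hence, if $g=h+|\varphi'|\vartheta\ell$ for a function $\ell(r)$, then
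$$\hat m_g'+(\lambda_0'+\mu_0')\hat m_g=m_h'+(\lambda_0'+\mu_0')\,re^{-2\lambda_0}\ell .$$
Either choice $\ell=\lambda_h$ or $\ell=e^{2\lambda_0}\hat m_g/r$ thus forces $\hat m_g=m_h$. This proves bijectivity.

With this $\ell$, (4) gives $\chi_0K_m\hat m_g=-(E+\vartheta)\ell$, and so
$$\mathcal Q(g)=\|h\|^2-2\int Eg\ell\,dz-\int\ell^2\Big(|\varphi'|\vartheta^2+e^{\mu_0}\frac{(\gamma^2-w^2)^2}{\gamma^3}F_0\Big)dz .$$
Since $\int Eg\,d\nu=(re^{\mu_0-\lambda_0}\ell)'$, the second term equals
$$\int e^{\mu_0-\lambda_0}\big(r\lambda_0'-r\mu_0'-1\big)\ell^2dr.$$
Next, $\int|\varphi'|\vartheta^2dv=e^{\mu_0}\int(3w^2/\gamma-w^4/\gamma^3)f_0\,dv$. So the bracket in the third term has $v$-integral $e^{\mu_0}(\rho_0+p_0)$, and the third term equals
$$-\int e^{\mu_0-\lambda_0}r(\lambda_0'+\mu_0')\ell^2dr.$$
The sum of the three terms is $\mathcal A(h)$.

Finally, $\mathcal T\xi=-\{\xi,E\}$, where $\{a,b\}=a_rb_u-a_ub_r$. The functions $|\varphi'|\psi$ with $\psi\in C_c^1(\Omega_0)$ form a dense, flow-invariant subspace of $D(\mathcal T)$, and hence a core. On this core, $\int E\,\mathcal T\xi\,d\nu=-\partial_r\int\xi E\,\partial_uE\,d\nu$. So for $g=\mathcal T\xi$ we get $\ell=-4\pi r\chi_0j_\xi$, which means $h=\mathcal B\xi$. ∎

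Thus (S) says that $\mathcal Q(g)>0$ whenever $g\ne0$ and $\int q(E,L)g\,dz=0$ for all $q$. The form of $\mathcal L$ is $\mathcal Q(\mathcal T\xi)$.

## 3. The uniform momentum bound

In this section the solution is $\varepsilon$-close on a time interval $[0,T]$.

Consider a causal geodesic of rest mass $\mathfrak m\in\{0,1\}$. It obeys (1) with $\gamma^2=\mathfrak m^2+w^2+L/r^2$. It need not lie in the support of $f$. If $M>0$, we follow it only while $r\ge r_*$.

Put $\beta=w/\gamma$ and $\Gamma=\beta\,\partial_t\lambda+N\mu'$. Then
$$\dot r=N\beta,\qquad \frac{d}{dt}\ln\gamma=-\beta\Gamma,\qquad \dot\beta=-(1-\beta^2)\Gamma+\frac{NL}{r^3\gamma^2}. \tag{9}$$
The sources are $O((1+r)^{-2})$, so $|\Gamma|+|\dot\beta|\le C/r$. All constants in this section are independent of the geodesic.

**Lemma 6.** *There is a function $J(t,r)$ with $|J|\le C\varepsilon^{1/3}r(1+r)^{-2}$ such that, along every causal geodesic and at times when $r>0$,*
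$$\Gamma+\frac{d}{dt}J(t,r(t))=N\mu_0'+O\big(\varepsilon^{1/3}(1+r)^{-2}\big). \tag{10}$$

*Proof.* Multiplying the Vlasov equation by $w$ and integrating in $v$ gives
$$\partial_tj+2j\,\partial_t\lambda+N\Big(p'+\frac2r(p-p_T)+\mu'(\rho+p)\Big)=0 .$$
Set $A=4\pi re^{2\lambda}j$ and $\Pi=4\pi r\chi p$. By (2), this identity becomes
$$\partial_tA+\partial_r\Pi=S,\qquad S=4\pi\chi\Big(2p_T-p-e^{2\lambda}\frac mr(\rho+p)\Big).$$
For the steady state it reads $\Pi_0'=S_0$. By Lemma 4, $|A|\le Cr\tilde n$ and $|S-S_0|\le C\tilde n$.

We have $n\le C$ and $\int r^2n\,dr\le\varepsilon$. Splitting the integral at $r=\varepsilon^{1/3}$ gives $\int\tilde n\,dr\le C\varepsilon^{1/3}$. Consequently
$$\int_r^\infty\tilde n\,ds+\frac{|m-m_0|}{r^2}\le\frac{C\varepsilon^{1/3}}{(1+r)^2},\qquad \int_r^\infty s\tilde n\,ds\le\frac{C\varepsilon^{1/3}}{1+r},\qquad \int_{r_*}^rs\tilde n\,ds\le C\varepsilon^{1/3}r. \tag{11}$$

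Let $I=-\int_r^\infty A\,ds$. Then
$$\partial_rI=A,\qquad \partial_tI=-(\Pi-\Pi_0)-\int_r^\infty(S-S_0)\,ds.$$
Put $J=I$ if $M>0$, and $J=I(t,r)-e^{-r}I(t,0)$ if $M=0$. By (11), and since $\Pi=\Pi_0=0$ at $r=0$, the bound on $J$ holds and
$$\frac{dJ}{dt}=AN\beta-\Pi+\Pi_0+O\big(\varepsilon^{1/3}(1+r)^{-2}\big).$$
On the other hand, (2) gives $\Gamma=-AN\beta+\Pi+\chi m/r^2$. The pointwise matter terms cancel in the sum, leaving $\Pi_0+\chi m/r^2$. By (11) and Lemma 4(b), this differs by an admissible error from $\Pi_0+\chi_0m_0/r^2=N_0\mu_0'$, and hence from $N\mu_0'$. ∎

Define the corrected energy and radial velocity
$$X=\ln(e^{\mu_0}\gamma)-\beta J,\qquad \tilde\beta=\beta-(1-\beta^2)J.$$
We have $|\dot\beta J|\le C\varepsilon^{1/3}(1+r)^{-2}$. So (9) and (10) give
$$\dot X=O\Big(\frac{\varepsilon^{1/3}}{(1+r)^{2}}\Big),\qquad \dot{\tilde\beta}=N\Big(\frac L{r^3\gamma^2}-(1-\beta^2)\mu_0'\Big)+O\Big(\frac{\varepsilon^{1/3}}{(1+r)^{2}}\Big). \tag{12}$$

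**Proposition 7.** *If $\varepsilon$ is small, independently of $T$, then every causal geodesic satisfies*
$$\gamma(t)\le C_0\max\{\gamma(0),\gamma_*(L)\}\qquad(0\le t\le T).$$

*Proof.* Take $\varepsilon$ so small that $|J|\le1$. Put $Y=r\tilde\beta$, so that $|Y|\le2r$. By (12) and $1-\beta^2=(\mathfrak m^2+L/r^2)/\gamma^2$,
$$\dot Y=N\Big(1-\frac{\mathfrak m^2(1+r\mu_0')+L\mu_0'/r}{\gamma^2}\Big)+O(\varepsilon^{1/3}).$$
Since $N$ is bounded below, $\dot Y\ge c$ whenever $\gamma\ge\gamma_*(L)$. At such times
$$\frac d{dt}\big(X-\arctan Y\big)\le\frac{C\varepsilon^{1/3}}{(1+r)^2}-\frac c{1+4r^2}\le0 .$$
Passages through $r=0$ do not affect this monotonicity. They are isolated, because $v\neq0$, and $X$ and $Y$ are continuous there, because $J(t,0)=0$.

So on any time interval on which $\gamma\ge\gamma_*(L)$, the quantity $X$ increases by at most $\pi$. Hence $\gamma$ increases by at most the factor $C_0$. ∎

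The essential point is that $C_0$ and $\gamma_*$ do not depend on $P$.

When $M>0$, we must also show that falling into the hole releases no energy. Call a particle *stray* if initially $r\le r_0$ or $L<L_0$. The total number $\mathcal S$ of stray particles is at most $\|F(0)-F_0\|_1$. If $M=0$, put $\mathcal S=0$.

**Lemma 8.** *Let $M>0$, let the data lie in $\mathcal D$, and let $\varepsilon$ be small.*

*(a) A particle that reaches $r_*$ stays in $r<r_*$ afterwards.*

*(b) A particle that is not stray satisfies $E\ge E_1$ and $\chi_0K(m)\ge E_1$ whenever $r_*\le r\le r_0$.*

*Proof.* (a) For $r\le3M$ we have $r\mu'\ge M/(r-2M)\ge1$. There, $w=0$ implies $\dot w<0$ by (1). The particle arrives with $w\le0$, so $w<0$ afterwards.

(b) On $r\le r_0$, the function $\Psi_L$ is a constant multiple of the Schwarzschild potential. For $L\ge L_0$ it has positive derivative on $(2M,s_L)$. On $[s_L,r_0]$ it is at least $\Psi_L(r_0)\ge E_0+4\eta$. By compactness, $\Psi_L'\ge c$ on
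$$\mathcal R=\{r_*\le r\le r_0,\ L_0\le L\le L_1,\ e^{\mu_0}\gamma\le E_0+3\eta\}.$$
The main term of $\dot{\tilde\beta}$ in (12) equals $-N(1-\beta^2)\Psi_L'/\Psi_L$, and $1-\beta^2\ge\gamma^{-2}$. So $\dot{\tilde\beta}\le-c$ in $\mathcal R$. A visit to $\mathcal R$ therefore lasts a bounded time. By (12), $e^{\mu_0}\gamma$ changes by $O(\varepsilon^{1/3})$ during the visit.

A particle that is not stray cannot enter $\mathcal R$ through $r=r_0$, where $e^{\mu_0}\gamma\ge E_0+4\eta$. By (a), it cannot enter through $r=r_*$. So it enters with $e^{\mu_0}\gamma=E_0+3\eta$. Thus $e^{\mu_0}\gamma\ge E_0+2\eta$ whenever $r_*\le r\le r_0$. At the particle's position in $Z$, both $E$ and $\chi_0K(m)$ equal $e^{\mu_0}\gamma\,(1+O(\sqrt\varepsilon))$. ∎

**Corollary 9.** *Let $\varepsilon$ be small. A solution with $\varepsilon/2$-close data in $\mathcal D$ exists and is an $\varepsilon$-close state up to and including the first time at which $\|F-F_0\|_1+\sigma=\varepsilon$. If there is no such time, this holds for all $t\ge0$.*

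*Proof.* While the solution is $\varepsilon$-close, Proposition 7 and Lemma 8(a) give $\gamma\le P/2$ on its support in $r>r_*$. Lemma 4(b) gives $|\lambda-\lambda_0|\le1/2$. The bounds on $f$ and $L$ are conserved. The claim follows by continuity and the Cauchy theory. ∎

## 4. The Lyapunov functional

Let $\Theta(F,L)=-\int_0^F\varphi^{-1}(s,L)\,ds$ and $\chi_*=\chi_0(r_*)$. For a state, define
$$\mathcal H=m(\infty)-m_0(\infty)-\chi_*\sigma+\int\big[(\bar E-E)F+\Theta(F,L)-\Theta(F_0,L)\big]dz,$$
$$\Delta=\sup_\theta\Big|\int\big(\theta(F,L)-\theta(F_0,L)\big)dz\Big| .$$
The supremum is over measurable $\theta$ that are 1-Lipschitz in the first variable and satisfy $\theta(0,L)=0$.

**Lemma 10.** *Let $c_*=\chi_*(1-E_0/E_1)$. For a solution as in Corollary 9, while it is $\varepsilon$-close,*
$$\mathcal H(t)+c_*\sigma(t)\le\mathcal H(0)+2\mathcal S,\qquad \Delta(t)\le C\big(\|F(0)-F_0\|_1+\sigma(t)\big).$$

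*Proof.* Since $\partial_tm=-4\pi r^2Nj$, the mass $m(\infty)$ is conserved. If $M=0$, all integrals $\int\theta(F,L)\,dz$ are conserved as well, and we are done.

Let $M>0$, and let $\mathcal N(t)$ be the number of particles that have crossed $r_*$. At $r=r_*$,
$$\dot\sigma=\int K(m)|\dot r|F\,d\nu,\qquad \dot{\mathcal N}=\int|\dot r|F\,d\nu.$$
So Lemma 8 gives $\chi_*\sigma\ge E_1(\mathcal N-\mathcal S)$.

The integrals $\int\theta(F,L)\,dz$ change only by the loss of these particles. Hence $\Delta(t)\le\|F(0)-F_0\|_1+\mathcal N$. Since $\Theta\ge-E_0F$, the integral of $\Theta$ increases by at most $E_0\mathcal N$. Only stray particles contribute to $\int(\bar E-E)F\,dz$, so this term is at most $E_1\mathcal S$. Altogether,
$$\mathcal H(t)-\mathcal H(0)\le-\chi_*\sigma+E_0\mathcal N+E_1\mathcal S.$$
Now insert $\mathcal N\le\mathcal S+\chi_*\sigma/E_1$. ∎

We next expand $\mathcal H$ at an $\varepsilon$-close state. Write $\delta m=m-m_0$ and $\delta F=F-F_0$. By (5),
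$$(\chi_0\,\delta m)'=\chi_0\int\Big[K(m)\,\delta F+\big(K(m)-K(m_0)-K_m\delta m\big)F_0\Big]d\nu. \tag{13}$$
Integrate from $r_*$ to $\infty$, and use Taylor's formula with $|\delta m|/r\le C\varrho$. This gives
$$\mathcal H=d+\int\chi_0\Big(K_m\,\delta m\,\delta F+\tfrac12K_{mm}(\delta m)^2F_0\Big)dz+O(\varrho^3). \tag{14}$$
In particular, by Lemma 4(d),
$$|\mathcal H|\le C(d+\sigma^2). \tag{15}$$

**Lemma 11.** *Consider a sequence of $\varepsilon$-close states with $0<d_k=s_k^2/2\to0$ and $\sigma_k=o(s_k)$. Along a subsequence, $g_k=\delta F_k/s_k$ converges weakly in $L^1(Z)$ to some $g\in H$ with $\|g\|\le1$. Moreover,*
$$\frac{\delta m_k}{rs_k}\to\frac{\hat m_g}r\ \text{ uniformly},\qquad \frac{\mathcal H_k}{d_k}\to1+\mathcal C(g).$$

*Proof.* By (6) and (8), uniformly for $\psi$ in bounded subsets of $L^\infty$,
$$\int\psi g_k\,dz\le\frac12+\frac12\int|\varphi'|\psi^2dz+o(1). \tag{16}$$
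Take $\psi=b\,\mathbf 1_G\operatorname{sgn}g_k$, with $b>0$ and $G\subset Z$ measurable. Then
$$\int_G|g_k|\le\frac1{2b}+\frac b2\int_G|\varphi'|+o(1),$$
uniformly in $G$. Since $\varphi'\in L^1$, the sequence is bounded, uniformly integrable and tight. By the Dunford–Pettis theorem, a subsequence converges weakly to some $g$.

The limit satisfies (16) without the error term. So $g$ vanishes off $\Omega_0$. Taking for $\psi$ the truncations of $g/|\varphi'|$ gives $\|g\|\le1$.

By (13), $\chi_0\,\delta m_k/s_k=\int_{r_*}^r\int Eg_k\,d\nu\,dr'+o(1)$, uniformly in $r$. This converges pointwise to $\chi_0\hat m_g$. The convergence is uniform, by uniform integrability and tightness. Since $|\delta m_k|\le Cs_kr^{3/2}$, it remains uniform after division by $r$. Now pass to the limit in (14). ∎

## 5. Proof of Theorem 1

**Proposition 12.** *Assume (S). There are $C_1,\varepsilon>0$ such that every $\varepsilon$-close state satisfies*
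$$d\le C_1\mathcal H+C_1^2(\sigma^2+\Delta^2).$$

*Proof.* Otherwise there are $1/k$-close states with $d_k>k\mathcal H_k+k^2(\sigma_k^2+\Delta_k^2)$. By (15),
$$(1+Ck)d_k>(k^2-Ck)\sigma_k^2+k^2\Delta_k^2.$$
So for large $k$ we have $d_k>0$, and $\sigma_k^2+\Delta_k^2=o(d_k)$. Lemma 11 yields $g$ with $\|g\|\le1$ and $1+\mathcal C(g)\le0$. Hence $g\ne0$ and $\mathcal Q(g)\le0$.

Let $q$ be bounded and Lipschitz, and put $\theta(F,L)=\int_0^Fq(\varphi^{-1}(s,L),L)\,ds$. The integrand defining $D$ has one sign between $F_0$ and $F$. Therefore
$$|\theta(F,L)-\theta(F_0,L)-q(\bar E,L)\,\delta F|\le\operatorname{Lip}(q)\,D.$$
It follows that
$$\Big|\int q(\bar E,L)\,\delta F_k\,dz\Big|\le\|q\|_\infty\Delta_k+\operatorname{Lip}(q)\,d_k=o(s_k).$$
So $\int q(E,L)g\,dz=0$ for all $q$. By Lemma 5, this contradicts (S). ∎

Fix $\varepsilon$ small enough for §§3–4 and Proposition 12. Let $\mathring f\in\mathcal D$ with $\delta$ small. Initially $|m-m_0|\le C\min(\delta,r^3)\le C\delta^{2/3}r$. So the data satisfy $2m<r$ and define a state with $\sigma=0$. By Lemma 4(e) this state is $C\delta$-close, and by (15) we have $|\mathcal H(0)|+\mathcal S\le C\delta$.

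While the solution is $\varepsilon$-close, Lemma 10 and Proposition 12 give
$$d+C_1c_*\sigma\le C\delta+C\sigma^2.$$
Since $\sigma\le\varepsilon$, the last term is absorbed if $\varepsilon$ was chosen small enough. Thus $d+\sigma\le C\delta$. By Lemma 4(d),
$$\|F-F_0\|_1+\sigma\le\varrho\le C\sqrt\delta<\varepsilon$$
if $\delta_0$ is small. By Corollary 9, the solution is global and $\varepsilon$-close for all $t\ge0$. The stated estimates follow from Lemma 4(b),(e) and $\gamma\le P$.

Let $M=0$. Negative times follow from the symmetry $(t,v)\mapsto(-t,-v)$. By Proposition 7, $\gamma$ is bounded along every causal geodesic. It cannot tend to zero in finite time, because $\Gamma$ is bounded. Also $|\dot x|\le1$. So the geodesic exists for all $t\in\mathbb R$. Its affine parameter $\tau$ satisfies $d\tau/dt=e^\mu/\gamma$, which is bounded below. Hence the geodesic is complete. ∎

## 6. Proof of Theorem 2

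### Step 1: a Chetaev function for the linear flow

An *observable* is a functional $\mathsf o(g)=\langle g,\xi\rangle$ with $\xi\in D(\mathcal T)$. Define $\dot{\mathsf o}(g)=-\mathcal Q(g,\mathcal T\xi)$. Step 2 shows that this is its derivative along the linearized flow. Extend the dot to polynomials in observables by the Leibniz rule.

Write $g_\pm$ for the even and odd parts of $g$ in $u$. The operator $\mathcal T$ reverses parity, and $\mathcal Q(g)=\mathcal Q(g_+)+\|g_-\|^2$.

Since $\mathcal C$ is compact, the form $\mathcal Q(\mathcal T\xi)$ has finite negative index. So the negative spectrum of $\mathcal L$ consists of finitely many eigenvalues $-\omega_j^2$, with $\omega_j>0$ and orthonormal eigenfunctions $e_j$. By (U) there is at least one. Put
$$\mathsf y_j(g)=\langle g,e_j\rangle,\qquad \mathsf x_j(g)=-\omega_j^{-1}\mathcal Q(g,\mathcal Te_j)=:\langle g,\xi_j\rangle .$$
The eigenvalue equation and parity give $\mathsf x_j(\mathcal T\xi)=\omega_j\langle\xi,e_j\rangle$ for all $\xi\in D(\mathcal T)$. Hence $\xi_j\in D(\mathcal T)$ and $\mathcal T\xi_j=-\omega_je_j$. So $\mathsf x_j$ is an observable, and
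$$\dot{\mathsf x}_j=\omega_j\mathsf y_j,\qquad \dot{\mathsf y}_j=\omega_j\mathsf x_j.$$

For odd $\xi$, the spectral theorem gives $\mathcal Q(\mathcal T\xi)\ge-|\mathsf x(\mathcal T\xi)|^2$. By density,
$$\mathcal Q(g)+|\mathsf x(g)|^2\ge\|g_-\|^2\qquad\text{on } H^0:=\overline{\operatorname{im}\mathcal T}=(\ker\mathcal T)^\perp. \tag{17}$$
The form on the left is the identity plus a compact form. So its null space $H^{00}\subset H^0$ is finite-dimensional, and it consists of even functions.

Choose finitely many observables $\mathsf z_i$, given by even $\xi$, with no common zero on $H^{00}\setminus\{0\}$. By parity, $|\dot{\mathsf z}(g)|\le C\|g_-\|$. Let $\mathsf b_1,\mathsf b_2,\dots$ be the observables given by an orthonormal basis of $\ker\mathcal T$. They satisfy $\dot{\mathsf b}_i=0$. For $\alpha>0$ and $k\in\mathbb N$, define
$$V=\mathsf x\cdot\mathsf y-\alpha|\mathsf z|^2-k\sum_{i\le k}\mathsf b_i^2,\qquad\text{so that}\qquad \dot V=\sum_j\omega_j(\mathsf x_j^2+\mathsf y_j^2)-2\alpha\,\mathsf z\cdot\dot{\mathsf z}.$$

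The set $\Sigma=\{g:\|g\|\le1,\ \mathcal C(g)\le-1\}$ is weakly compact. On it, $g\ne0$ and $\mathcal Q(g)\le0$. We claim that for small $\alpha$ and then large $k$,
$$\max(-V,\dot V)>0\quad\text{on }\Sigma. \tag{18}$$

If this fails for all $k$, a weak limit of counterexamples gives $g\in\Sigma\cap H^0$ with $\mathsf x\cdot\mathsf y\ge\alpha|\mathsf z|^2$ and $\dot V\le0$. By (17), $|\mathsf y|\le\|g_-\|\le|\mathsf x|$. Hence $\sqrt\alpha\,|\mathsf z|\le|\mathsf x|$, and
$$0\ge\dot V\ge(\min_j\omega_j-C\sqrt\alpha)|\mathsf x|^2.$$
For small $\alpha$ this forces $\mathsf x=0$, and so $\mathsf z=0$. By (17), $g\in H^{00}$, and so $g=0$. This contradiction proves (18).

The function $g^*=\mathcal Te_1+\frac12\omega_1e_1$ lies in $H^0$. It has $\mathcal Q(g^*)=-\frac34\omega_1^2$ and $\mathsf x\cdot\mathsf y=\frac12\omega_1^2$. So for small $\alpha$,
$$\mathcal Q(g^*)<0<V(g^*). \tag{19}$$

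The functions $V$ and $\dot V$ are weakly continuous, so the left side of (18) has a positive minimum on $\Sigma$. Thus (18) and (19) survive small changes of the finitely many $\xi$'s in the graph norm of $\mathcal T$, and small changes of $g^*$ in $H$. Using the core from Lemma 5, we may assume that $g^*\in C_c^\infty(\Omega_0)$ and that every observable in $V$ has the form
$$\mathsf o(g)=\int\psi g\,dz,\qquad\psi\in C_c^1(\Omega_0).$$
Then $V(\delta F)$ is defined for every state. By Lemma 4(d), $|V(\delta F)|\le Cd$ for $\varepsilon$-close states.

### Step 2: the nonlinear flow

We claim that there are $c,\varepsilon>0$ with the following property. If at some time a solution is $\varepsilon$-close, with $\mathcal H+c_*\sigma\le0$ and $V(\delta F)>0$, then at that time
$$\frac d{dt}V(\delta F)\ge c\,d. \tag{20}$$

Let $\delta\mathcal E=\mathcal E-E$. The Vlasov equation and an integration by parts give
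$$\frac d{dt}\int\psi F\,dz=\int\{\psi,\mathcal E\}F\,dz=\int\{\psi,E\}\big(\delta F+|\varphi'|\,\delta\mathcal E\big)dz+\int\{\psi,\delta\mathcal E\}\,\delta F\,dz. \tag{21}$$
On $\operatorname{supp}\psi$, equations (2) and Lemma 4 give $|\partial_r\delta\mathcal E|+|\partial_u\delta\mathcal E|\le C\tilde n$. So the last integral is bounded by $C\int\tilde n\,n\,dx\le C\varrho^2$.

Suppose the claim fails for $c=\varepsilon=1/k$, for every $k$. Then $0<d_k\to0$. By (15), $c_*\sigma_k\le C(d_k+\sigma_k^2)$, so $\sigma_k=O(d_k)$. Lemma 11 applies, and its limit $g$ lies in $\Sigma$ because $\mathcal H_k\le0$.

By (5) and $\mathcal E=\chi K(m)$, we have, pointwise and boundedly on $\operatorname{supp}\psi$,
$$\frac{\delta\mathcal E_k}{s_k}\to\hat{\mathcal E}:=\chi_0K_m\hat m_g+E\int_r^\infty\!\!\int\big(K_mg+K_{mm}\hat m_gF_0\big)d\nu\,dr'.$$
By Fubini's theorem, $\int\hat{\mathcal E}\tilde g\,dz=\mathcal C(g,\tilde g)$. We use this with $\tilde g=|\varphi'|\{\psi,E\}=-\mathcal T(|\varphi'|\psi)$. Then (21), divided by $s_k$, converges to $\mathcal Q(g,\tilde g)=\dot{\mathsf o}(g)$.

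It follows that $V(g)\ge0$ and $\dot V(g)\le0$. This contradicts (18), and (20) is proved.

### Step 3: the data

Let $F^s=F_0+sg^*$. For small $s$, the first equation in (5) has a solution $m=m_0+O(s)$ that equals $m_0$ to the left of $\operatorname{supp}g^*$. Put $\mathring f^s(r,w,L)=F^s(r,e^\lambda w,L)$.

This is a $Cs$-close state with $\sigma=\mathcal S=0$ and $d=\frac12s^2\|g^*\|^2+o(s^2)$. By (13), (14) and (19),
$$\mathcal H=\tfrac12s^2\mathcal Q(g^*)+o(s^2)<0,\qquad V(\delta F)=s^2V(g^*)>cs^2 .$$
If $f_0\in C^1$, then $\mathring f^s\in\mathcal D$. Moreover $\mathring f^s\to f_0$ in $C^1$, because $\lambda-\lambda_0$ vanishes near $r=0$ and tends to zero in $C^1$. If $f_0\notin C^1$, replace $\mathring f^s$ by an element of $\mathcal D$ without stray particles, so close in $L^1$ that the strict inequalities persist.

By Lemma 10, $\mathcal H+c_*\sigma\le0$ while the solution is $\varepsilon$-close. By (20) and $V\le Cd$, the quantity $V(\delta F)$ stays positive and is at least $cs^2e^{ct}$. But it is bounded on $\varepsilon$-close states. By Corollary 9, there is therefore a time $t_s\le C|\ln s|$ with $\|F-F_0\|_1+\sigma=\varepsilon$.

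Conservation of mass gives $\sigma\le Cs+C\|f-f_0\|_{L^1(r>r_*)}$. So Lemma 4(e) yields $\|f(t_s)-f_0\|_{L^1(r>r_*)}\ge c\varepsilon$ for small $s$. ∎

## 7. Proof of Theorem 3

### Part (c)

Under these hypotheses, [GRS, Proposition 5.1] states that $\ker\mathcal T$ consists of the functions of $(E,L)$ in $H$, and that $\operatorname{im}\mathcal T=(\ker\mathcal T)^\perp$. The functions $|\varphi'|q(E,L)$ are dense in $\ker\mathcal T$. So if $g$ satisfies the constraints, then $g_+=\mathcal T\xi$ with $\xi$ odd. Hence
$$\mathcal Q(g)\ge(\inf\operatorname{spec}\mathcal L)\,\|\xi\|^2+\|g_-\|^2,$$
which is positive unless $g=0$.

### Parts (a) and (b)

Put $y=\ln E_0-\mu_0$. Then $f_\kappa=\Phi(1-e^{-y}\gamma)$, $\rho_0=\mathsf G(y)$ and $p_0=\mathsf P(y)$. The functions $\mathsf G,\mathsf P$ are $C^1$, with $\mathsf G'=e^{\mu_0}\int\gamma^2|\varphi'|\,dv$ and $\mathsf P'=\mathsf G+\mathsf P$. The steady state solves
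$$m'=4\pi r^2\mathsf G(y),\qquad y'=-\frac{m/r^2+4\pi r\mathsf P(y)}{1-2m/r},\qquad m(0)=0,\quad y(0)=\kappa. \tag{22}$$
Substituting $m/r^3=4\pi\int_0^1\tau^2\mathsf G(y(r\tau))\,d\tau$ turns this into a regular Volterra equation for $y$. So the solution is $C^1$ in $\kappa$. Let $R_\kappa$ be the zero of $y$.

With $b=\chi_0e^{2\lambda_0}(2r\mu_0'+1)/r^2$, we have $\mathcal A(h)=\|h\|^2-\int b\,m_h^2\,dr$. The choices $q=E$ and $q=1$ in (3) give the constraints
$$\delta\mathsf M(h):=m_h(\infty)=0,\qquad \delta\mathsf N(h):=\iint e^{\lambda_0}(h+\lambda_hf_0)=0.$$
Let $H_1=\{\delta\mathsf M=0\}$ and $H_2=\{\delta\mathsf M=\delta\mathsf N=0\}$. Positivity of $\mathcal A$ on either space implies (S).

**Step 1: $\partial_\kappa m>0$ on $(0,R_\kappa]$ for small $\kappa$.** Let $\mathsf n=k+\frac32\in(\frac32,3)$. We have
$$\mathsf G=4\pi\int_1^\infty\Phi(1-e^{-y}\gamma)\,\gamma^2\sqrt{\gamma^2-1}\,d\gamma,\qquad \mathsf G'=4\pi\int_1^\infty\Phi(1-e^{-y}\gamma)\,\partial_\gamma\big(\gamma^3\sqrt{\gamma^2-1}\big)d\gamma.$$
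Hence, as $y\downarrow0$, we have $\mathsf G\sim c'y^{\mathsf n}$, $\mathsf G'\sim \mathsf nc'y^{\mathsf n-1}$ and $\mathsf P=O(y^{\mathsf n+1})$, with $c'>0$.

Rescale by $y=\kappa\bar y$, $m=\kappa^{(3-\mathsf n)/2}\bar m$ and $s=\kappa^{(\mathsf n-1)/2}r$. As $\kappa\to0$, the nonlinearities in the Volterra equation converge in $C^1$ to those of the Lane–Emden system
$$\bar m'=4\pi c's^2\bar y_+^{\mathsf n},\qquad \bar y'=-\bar m/s^2.$$
By Gronwall's lemma, $\bar y$, $\bar m/s^3$ and their derivatives with respect to $\bar y(0)$ converge uniformly on bounded intervals.

The Lane–Emden solution changes sign at a finite radius. By its scaling symmetry,
$$\frac{\partial\bar m}{\partial\bar y(0)}=\frac{3-\mathsf n}2\,\bar m+\frac{\mathsf n-1}2\,s\bar m'.$$
This is at least $cs^3$ on bounded intervals, which proves the claim.

**Step 2: $\mathcal A>0$ on $H_1\setminus\{0\}$ for small $\kappa$.** Let $a=4\pi r^2\mathsf G'(y)/\chi_0$. Differentiating (22) in $\kappa$ gives
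$$(\partial_\kappa m)'=a\chi_0\partial_\kappa y,\qquad (\chi_0\partial_\kappa y)'=-b\,\partial_\kappa m.$$
So $W=\chi_0\partial_\kappa y/\partial_\kappa m$ satisfies $W'=-b-aW^2$ on $(0,R_\kappa]$. For $h\in H_1$, Cauchy–Schwarz in $v$ gives
$$\mathcal A(h)\ge\int_0^{R_\kappa}\Big(\frac{m_h'^2}a-b\,m_h^2\Big)dr=\int_0^{R_\kappa}\frac{(m_h'-aWm_h)^2}a\,dr .$$
The boundary term $Wm_h^2$ vanishes at $R_\kappa$ because $m_h(R_\kappa)=0$. It vanishes at $0$ because $W=O(r^{-3})$ and $m_h^2=o(r^3)$.

If the last integral is zero, then $m_h$ is a multiple of $\partial_\kappa m$. Since $m_h(R_\kappa)=0$, this forces $m_h=0$, and then $\mathcal A(h)=\|h\|^2$.

**Step 3: continuation in $\kappa$.** For $i=1,2$, let
$$\Lambda_i(\kappa)=\sup\Big\{\int b\,m_h^2\,dr:\ h\in H_i,\ \|h\|\le1\Big\}.$$
Write $h=\varpi_\kappa\tilde h$, with $\varpi_\kappa=(e^{-\lambda_0}|\varphi'|)^{1/2}$ and $\tilde h\in L^2(\mathbb R^6)$. The map $\kappa\mapsto\varpi_\kappa$ is continuous into $L^2$, by continuity of dilations of $\Phi'$ in $L^1_{\rm loc}$. Locally uniformly in $\kappa$, the supports are bounded, $\int\varpi_\kappa^2dv\le C$, and $b\le C/r^2$. So $\tilde h\mapsto\sqrt b\,m_h$ is a Hilbert–Schmidt operator that depends continuously on $\kappa$.

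Let $\mathfrak n_0=\int f_0\,dv$. The two constraints say that $\tilde h$ is orthogonal to
$$\varpi_\kappa\gamma\qquad\text{and}\qquad\varpi_\kappa\Big(e^{\lambda_0}+\gamma\int_r^\infty4\pi se^{3\lambda_0}\mathfrak n_0\,ds\Big).$$
These vectors are linearly independent and continuous in $\kappa$. So $\Lambda_i$ is attained and continuous. By Step 2, $\Lambda_2\le\Lambda_1<1$ for small $\kappa$. It remains to show that $\Lambda_i=1$ can occur only at the stated critical points.

Suppose $\Lambda_i(\kappa)=1$. A maximizer $h\neq0$ satisfies
$$\mathcal A(h,\cdot)=c_1\,\delta\mathsf M+c_2\,\delta\mathsf N, \tag{23}$$
with $c_2=0$ if $i=1$. Written out, (23) says
$$h=|\varphi'|(c_2+EU),\qquad \chi_0U=c_1+\int_r^\infty\big(b\,m_h+4\pi c_2se^{3\lambda_0}\mathfrak n_0\big)ds.$$
Such an $h$ has radial pressure $p_h=c_2e^{-\mu_0}\mathfrak n_0+(\rho_0+p_0)U$. So the second equation holds for some $c_1$ exactly when
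$$U'=-b\,m_h/\chi_0-4\pi re^{2\lambda_0}p_h. \tag{24}$$
This is the linearization of the equation for $y$ in (22).

*Case $i=1$.* By uniqueness for the linearized Volterra equation, the solutions of (23) are exactly the multiples of $\partial_\kappa f_\kappa$. A nonzero one lies in $H_1$ if and only if $\mathsf M'(\kappa)=0$.

*Case $i=2$, polytropes.* Here $(E_0-E)|\varphi'|=kf_0$. So
$$h=\hat Af_0+|\varphi'|E\hat y,\qquad \hat A=kc_2/E_0,\qquad \hat y=U+c_2/E_0.$$
The steady states with ansatz $A\Phi$ are $Af_\kappa(\sqrt A\,x,v)$. Their mass and particle number are $\mathsf M/\sqrt A$ and $\mathsf N/\sqrt A$. By (24), the solutions of (23) are exactly the derivatives of this two-parameter family at $A=1$, in the direction $(\hat A,\hat y(0))$. Such a derivative lies in $H_2$ when
$$\mathsf M'\hat y(0)=\tfrac12\mathsf M\hat A,\qquad \mathsf N'\hat y(0)=\tfrac12\mathsf N\hat A.$$
This system has a nonzero solution if and only if $(\mathsf M/\mathsf N)'=0$.

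Conversely, a nonzero solution of (23) in $H_i$ has $\mathcal A(h)=0$. By Step 2, there are therefore no critical points at small $\kappa$, so $\kappa_i>0$. On $(0,\kappa_i)$, the continuous function $\Lambda_i$ starts below $1$ and never equals $1$. Hence $\mathcal A>0$ on $H_i\setminus\{0\}$ there, and (S) holds. ∎
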